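# A counterexample to the Breuillard–Le Donne conjecture on the growth of nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Pansu's theorem, word balls in a finitely generated nilpotent group satisfy $|B_S(n)|\sim c_Sn^d$. It was conjectured that the error is always $O(n^{d-1})$. We disprove this. For every $\gamma>2/3$ we construct a nilpotent group and a generating set for which the error is at least $n^{d-\gamma}$ for all large $n$. The unit sphere of the asymptotic cone has infinite codimension-one Hausdorff measure.

## 1. Introduction

Let $\Gamma$ be an infinite nilpotent group with a finite symmetric generating set $S$, word balls $B_S(n)$ and growth degree $d$. Pansu [9] proved that $|B_S(n)|/n^d$ converges to a constant $c_S>0$. Breuillard and Le Donne [4, Section 8] stated the following conjecture, which they describe as folklore.

**Conjecture.** For every such $\Gamma$ and $S$, one has $|B_S(n)|=c_Sn^d+O(n^{d-1})$.

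The conjecture would give $|B_S(n)\setminus B_S(n-1)|\lesssim |B_S(n)|/n$. This is the large-scale form of the 1-annular decay property. Together with a 1-Poincaré inequality, it is the hypothesis under which Björn, Björn and Lehrbäck [1, Theorem 1.3] show that thin annuli satisfy the Euclidean capacity estimate.

The best previous results are as follows.

- Stoll [11] proved the conjecture in nilpotency class at most 2.
- In class $k\ge3$, Breuillard and Le Donne [4] obtained the error $O(n^{d-2/(3k)})$. Gianella [7] improved it to $O(n^{d-1/k})$.
- Bodart [2] obtained power savings for virtually nilpotent groups. He also disproved a different conjecture of [4], that word metrics stay at bounded distance from Stoll metrics. This left the volume conjecture open.

We show that the conjecture is false, by a power of $n$.

**Theorem 1.** For every $\gamma\in(2/3,1)$ there are a torsion-free metabelian nilpotent group $\Gamma$, a finite symmetric generating set $S$ and a constant $C$ such that
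$$n^{d-\gamma}\le |B_S(n)|-c_Sn^d\le Cn^{d-1/2}\qquad\text{for all large }n.$$

Breuillard and Le Donne related their conjecture to the regularity of the unit sphere of the asymptotic cone; see [8] for a positive result in class 2. Our examples also settle whether this sphere must have finite area.

**Theorem 2.** The pair $(\Gamma,S)$ in Theorem 1 can be chosen with the following property. If its asymptotic cone has topological dimension $m$, then the unit sphere of the cone, in exponential coordinates, has infinite Euclidean $\mathcal H^{m-1}$ measure and lower Minkowski dimension at least $m-\gamma$.

The nilpotency class of our examples is large and depends on $\gamma$. We do not decide whether the weaker 1-annular decay property holds in every nilpotent group.

**Idea of the proof.** For a suitable $S$, the rescaled word ball is as large as a $1/n$-thickening of the limit ball. We construct a limit ball with many thin cracks.

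Near part of its boundary, every almost minimizing path must follow a prescribed program. The program includes winding around small squares, which forces six central coordinates close to a discrete set. Spare length $\delta$ can change these coordinates by $O(\delta)$. In one direction, which depends on the endpoint, it can change them only by $O(\delta^{3/2})$. This produces cracks of depth $\delta$ and width roughly $\delta^{3/2}$. Filling them with $1/n\approx\delta^{3/2}$ adds volume roughly $n^{-2/3}$.

Enlarging a generating set in commutator directions goes back to Breuillard's example in [3], and Section 3 is a calibration argument.

**Notation.** $\mathcal P_k(Y)$ and $H_k(Y)$ denote the polynomials of degree at most $k$ and the homogeneous polynomials of degree $k$ on a vector space $Y$. Paths in a Lie group are absolutely continuous and start at the identity. Their *velocity* is the left logarithmic derivative. Implicit constants may depend on the group and on the other fixed data, but not on the small parameters $\tau,\delta,\varepsilon$ or on the path considered.

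## 2. Reduction to a statement about Carnot balls

Let $G$ be a Carnot group of homogeneous dimension $d$, whose graded Lie algebra $\mathfrak g=\mathfrak g_1\oplus\mathfrak g_2\oplus\cdots$ is defined over $\mathbb Q$. Let $\mathcal X\subset\mathfrak g_1$ be a finite symmetric spanning set of rational vectors, and put $\Omega=\operatorname{conv}\mathcal X$.

The endpoints of paths on $[0,1]$ with velocity in $\Omega$ form the closed unit ball $\mathcal B$ of a Carnot–Carathéodory metric. Given $W\in\mathfrak g_2$, let $\mathcal B_\varepsilon$ be the compact set of endpoints obtained with velocities in $\Omega+[-\varepsilon,\varepsilon]W$.

**Proposition 2.1.** For every $\gamma>2/3$ there are such $G,\mathcal X,W$, with $G$ metabelian, and a central $Z\in\mathfrak g$, such that for all small $\varepsilon>0$
$$\big|\big(\mathcal B_\varepsilon\cap\mathcal B\exp([-\varepsilon,\varepsilon]Z)\big)\setminus\mathcal B\big|\ge\varepsilon^\gamma .$$

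This is proved in Sections 3–7. We first deduce the theorems.

By Malcev's theory [10, Chapter II], $\Gamma=\langle\exp\mathcal X\rangle$ is a cocompact lattice in $G$, and $\Gamma\cap[G,G]$ is cocompact in $[G,G]$. Fix a bounded fundamental domain $\mathcal F$ and normalize $|\mathcal F|=1$. Let $\pi:G\to\mathfrak g_1$ be the abelianization. Call a finite symmetric set $S\subset\Gamma$ *adapted* if $\exp\mathcal X\subset S$ and $\pi(S)=\mathcal X$.

**Lemma 2.2.** If $G$ is metabelian and $S$ is adapted, then $|B_S(n)|\le|\mathcal B|n^d+O(n^{d-1/2})$.

*Proof.* Write a word of length $k\le n$ as $\prod_i\exp(X_i)\exp(W_i)$, where $X_i\in\mathcal X$ and the $W_i$ lie in a fixed finite subset of $[\mathfrak g,\mathfrak g]$. Put $g_i=\exp X_1\cdots\exp X_i$. The word equals $\exp(\sum_i\operatorname{Ad}_{g_i}W_i)\,g_k$.

By Carathéodory's theorem, the sum equals $\sum_in_i\operatorname{Ad}_{g_i}W_i$ with real coefficients $0\le n_i\le n$, at most $\dim G+1$ of them nonzero. So the word equals $\prod_i\exp(X_i)\exp(n_iW_i)$, whose Carnot–Carathéodory norm is at most $n+O(\sqrt n)$. Hence $|B_S(n)|=|B_S(n)\mathcal F|\le(n+O(\sqrt n))^d|\mathcal B|$. ∎

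**Lemma 2.3.** There are an adapted $S$ and an integer $C$ such that $|B_S(n+C)|\ge n^d|\mathcal B_{1/n}|$ for all $n\ge1$.

*Proof.* After dilation by $n$, each point of $\mathcal B_{1/n}$ is the endpoint of a path $g:[0,n]\to G$ with velocity in $\Omega+[-1,1]W$. Write the horizontal part of the velocity as a convex combination $\sum_{X\in\mathcal X}\lambda_X(t)X$.

Choose $X_1,\dots,X_n$ successively, taking for $X_j$ an element $X$ that maximizes $\int_0^j\lambda_X-\#\{i<j:X_i=X\}$. The discrepancies $\int_0^j\lambda_X-\#\{i\le j:X_i=X\}$ then stay above $-1$ and sum to zero, so they are bounded. Thus $X_1+\dots+X_j-\pi(g(j))$ is bounded.

Since $\Gamma\cap[G,G]$ is cocompact in $[G,G]$, there are $s_j\in\Gamma$, with $s_0=1$, such that $\pi(s_j)=X_1+\dots+X_j$ and $g(j)^{-1}s_j$ lies in a fixed compact set. The elements $s_{j-1}^{-1}s_j$ project to $\mathcal X$ and lie in a compact set independent of $n$ and $g$. So they belong to a fixed adapted set $S$. It follows that $g(n)\in B_S(n+C)\mathcal F$ for a fixed $C$. Now compare measures. ∎

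*Proof of Theorems 1 and 2.* Apply Proposition 2.1 with $\gamma'\in(2/3,\gamma)$ and take $S$ from Lemma 2.3. For large $n$,
$$|B_S(n)|\ge(n-C)^d\big(|\mathcal B|+(n-C)^{-\gamma'}\big)\ge|\mathcal B|n^d+n^{d-\gamma}.$$
With Lemma 2.2, this gives $c_S=|\mathcal B|$ and Theorem 1.

By Pansu's theorem [9], the asymptotic cone of $(\Gamma,S)$ is $G$ with unit ball $\mathcal B$. Its unit sphere contains $\partial\mathcal B$. In exponential coordinates, multiplication by $\exp(tZ)$ is a translation. So each point of the set in Proposition 2.1 lies within $O(\varepsilon)$ of a point of $\partial\mathcal B$ on the same line parallel to $Z$. This gives the bound on the Minkowski dimension.

The integral, over lines parallel to $Z$, of the number of their intersections with $\partial\mathcal B$ is at most a constant times $\mathcal H^{m-1}(\partial\mathcal B)$ [6, 2.10.25]. Hence $\varepsilon^{\gamma'}\lesssim\varepsilon\,\mathcal H^{m-1}(\partial\mathcal B)$ for all small $\varepsilon$, and this measure is infinite. ∎

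## 3. Forcing almost minimizing paths to follow a program

This section shows how to impose any number of polynomial constraints on a path, with total penalty $O(\delta)$, while losing only one factor $\delta$ in volume.

### Polynomial extensions

Let $G_0$ be a rational Carnot group with first layer $\mathfrak h$, and let $\iota_0:G_0\to\Xi$ be a nonzero rational homomorphism to a vector space. Give $G_0\times\mathcal P_E(\Xi)$ the law
$$(g,p)(g',p')=\big(gg',\,p+p'(\cdot+\iota_0(g))\big).\tag{3.1}$$
Assign weight $E+1-k$ to $H_k(\Xi)$. A nonzero directional derivative maps $H_k$ onto $H_{k-1}$. So this is a rational Carnot group with first layer $\mathfrak h\oplus H_E(\Xi)$, and it is metabelian if $G_0$ is. A path $(g(t),p_t)$ with velocity $(X(t),\varphi_t)$ ends with polynomial component
$$p=\int\varphi_t\big(\cdot+\iota_0(g(t))\big)\,dt.\tag{3.2}$$

### Programs and runs

Fix a rational homomorphism $z=(\theta,z'):G_0\to T=\mathbb R^{15}\times T'$, and use the same letters for its differential. We call $\theta_1,\dots,\theta_{15}$ *clocks*. Let $\mathbf 1_i\in T$ be the $i$-th clock vector. Fix also a rational linear form $\sigma$ on $T'$.

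A *program* consists of the following data.

- For each *phase* $i=1,\dots,15$, a finite indexed family $\Sigma_i$ of rational vectors $X\in\mathfrak h$ with $z(X)\in\mathbf 1_i+T'$. For $i=1,15$ we require $\Sigma_i=\{X_i\}$ with $z(X_i)=\mathbf 1_i$.
- For each such $X$, a *penalty* $\Pi_X\ge0$. This is a rational homogeneous polynomial on $T'\times T'$, of a degree $E\ge1$ common to all $X$.

A *run* is a path in $G_0$ on $[0,1]$ whose velocity is written as
$$\sum_X\lambda_X(t)X+\operatorname{err}(t),\qquad\lambda_X\ge0,\quad\sum_X\lambda_X\le1,\quad\operatorname{err}\in L^1([0,1],\mathfrak h).$$
Put $d\mu_i=\sum_{X\in\Sigma_i}\lambda_X\,dt$. The *cost* of the run is $\int|\operatorname{err}|+\operatorname{Inv}+\operatorname{Pen}$, where
$$\operatorname{Inv}=\sum_{i<j}\int\mu_j([0,t])\,d\mu_i(t),\qquad\operatorname{Pen}=\int\sum_X\lambda_X(t)\,\Pi_X(z'(t),z'(1))\,dt.$$
A run is *neat* if it uses only $X_1$, with weight 1, on $[0,\frac1{50}]$, and only $X_{15}$, with weight 1, on $[\frac{49}{50},1]$.

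Let $\mathcal Z\subset T$ be a compact set on which $\frac12\le\sigma\le2$ and $\frac1{40}\le\theta_i\le\frac1{20}$ for all $i$.

**Proposition 3.1.** There are an extension $G=G_0\times U$ of the form (3.1), a set $\mathcal X$ as in Section 2, and a function $\Psi:\mathcal Z\times U\to\mathbb R$ with the following properties, for $z(g)\in\mathcal Z$ and small $\delta$.

(a) If $(g,p)\in\mathcal B$ and $\Psi(z(g),p)\ge1-\delta$, then $g$ is the endpoint of a run of cost $O(\delta)$.

(b) Suppose $g$ is the endpoint of a neat run of cost at most $\delta$. Then there is a set of $p\in U$, of measure $\gtrsim\delta$, on which $\Psi(z(g),p)\ge1-O(\delta)$. For each such $p$, the point $(g,p)$ is the endpoint of a path on $[0,1]$ with velocity in $\Omega$ that projects to a reparametrization of the run.

*Proof.* For a current state $z\in T$ and a final state $\bar z\in T$, let $\alpha$ be $z$ with its $\theta_1$ coordinate deleted. Let $\beta$ be $\bar z-z$ with its $\theta_{15}$ coordinate deleted. Let $\Xi=\mathbb R^{\dim T-1}\times\mathbb R^{\dim T-1}$, and write $(\alpha,\beta)=\zeta(\bar z)+\iota(z)$ with $\zeta,\iota:T\to\Xi$ linear. Use $\iota_0=\iota\circ z$ and $U=\mathcal P_E(\Xi)$.

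The quantities $z'$, $\bar z'$, $\theta_2,\dots,\theta_{15}$ and $\sigma=\sigma(\bar z')$ are linear functions of $(\alpha,\beta)$. So for $X\in\Sigma_i$ we can regard
$$\kappa_X=\Pi_X(z',\bar z')+\sigma^{E-1}\sum_{j>i}\theta_j$$
as an element of $H_E(\Xi)$.

Choose small rationals $0<\eta_2\ll\eta_1\ll1$. Let $\mathcal X$ consist of the following vectors and their negatives:

1. $(X,-\eta_1\kappa_X)$ for each $X$ in the program;
2. $(X_1,-\eta_1\kappa_{X_1}\pm\eta_2\alpha_kh)$ and $(X_{15},-\eta_1\kappa_{X_{15}}\pm\eta_2\beta_kh)$, for all coordinates $\alpha_k,\beta_k$ and all monomials $h$ of degree $E-1$;
3. $(0,\sigma^E)$;
4. $(X,0)$, for $X$ in a rational basis of $\mathfrak h$ scaled so that $|\sum_i\theta_i(X)|\le\frac12$.

These vectors span the first layer. Define
$$\Psi(\bar z,p)=\sum_i\theta_i(\bar z)+\sigma^{-E}p(\zeta(\bar z)).$$
By (3.2), the value of $\Psi$ at the endpoint of a path is the time integral of the *gain* of its velocity. The gain of $(X,\varphi)$ at time $t$ is $\sum_i\theta_i(X)+\sigma^{-E}\varphi(\alpha(t),\beta(t))$.

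(a) Write the velocity of a path to $(g,p)$ as a measurable convex combination of $\mathcal X$. Call all vectors other than those listed in 1–3 *irregular*, and let $\Delta$ be their total weight over $[0,1]$. The projection to $G_0$ is a run, with weights $\lambda_X$ coming from types 1 and 2, and with $\int|\operatorname{err}|\lesssim\Delta$.

The quantities $\alpha(t),\beta(t)$ are bounded independently of $\eta_1,\eta_2$. So irregular vectors have gain at most $\frac12$, while type 3 has gain 1. Therefore
$$1-\Psi\ge\frac\Delta2+\eta_1\sigma^{-E}\int\sum_X\lambda_X\kappa_X\,dt-C\eta_2\Big(\int|\alpha|\,d\mu_1+\int|\beta|\,d\mu_{15}\Big).$$
Since $\theta_j(t)=\mu_j([0,t])+O(\Delta)$,
$$\sigma^{-E}\int\sum_X\lambda_X\kappa_X\,dt\ge C^{-1}(\operatorname{Pen}+\operatorname{Inv})-C\Delta .$$
Also $|\alpha(t)|\lesssim\Delta+\sum_{j>1}\mu_j([0,t])$ and $|\beta(t)|\lesssim\Delta+\sum_{j<15}\mu_j([t,1])$. Hence the integrals of $|\alpha|$ and $|\beta|$ above are $O(\Delta+\operatorname{Inv})$.

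None of these constants depends on $\eta_1,\eta_2$. Choosing first $\eta_1$ and then $\eta_2$ small gives $1-\Psi\gtrsim\Delta+\operatorname{Inv}+\operatorname{Pen}$, which proves (a).

(b) Put $\bar z=z(g)$. Lift the run using type 1 for the program vectors and type 4 for the error. After reparametrization, this takes time $L=\sum_i\theta_i(\bar z)+O(\delta)<\frac45$. Then follow type 3 for time $1-L-t'$ and rest for time $t'$, where $0\le t'\le\delta$. Since $\int\sum_X\lambda_X\kappa_X=O(\delta)$, the endpoint has $\Psi=1-O(\delta)$. Moreover $\Psi$ has slope $-1$ as a function of $t'$.

On the initial stretch we may use convex combinations of the vectors of type 2. Translation along $\iota(\mathbf 1_1)\ne0$ fixes each $\alpha_k$, and the translates of $H_{E-1}$ along this segment span $\mathcal P_{E-1}$. So the resulting changes in $p$ form a symmetric convex set spanning $\sum_k\alpha_k\mathcal P_{E-1}$. In the same way, the final stretch gives a symmetric convex set spanning $\sum_k(\beta_k-\bar z_k)\mathcal P_{E-1}$.

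These two spaces sum to the hyperplane $\{p:p(\zeta(\bar z))=0\}$. By compactness of $\mathcal Z$, the available changes contain a ball of fixed radius in this hyperplane. They do not affect $\Psi$. Varying $t'$ as well gives a set of measure $\gtrsim\delta$. ∎

## 4. The construction

Fix an even integer $a\ge200$, and put $b=\frac32a-7$. For small $\tau>0$, set
$$\delta=\tau^a,\qquad\varepsilon=\tau^b.$$
The group and the program will depend on $a$, but not on $\tau$.

### 4.1. Five planes and a ladder

Let $Y=\mathbb R^5$, with coordinates $(u,w,s,\sigma,\rho)$. Identify $\mathbb R^3$ with the subspace $\sigma=\rho=0$. The linear forms
$$\ell_1=u,\quad\ell_2=u+w,\quad\ell_3=s,\quad\ell_4=u+2w+\sigma,\quad\ell_5=u+3w+\rho$$
form a basis of $Y^*$. Put $P=\ell_1\cdots\ell_5$ and $P_v=P/\ell_v$. Let $e_0,\dots,e_5$ be the standard basis of $\mathbb R^6$.

Enumerate as $(j_l,n_l)$, $1\le l\le J$, the pairs $(0,n)$ with $106\le n\le b$ together with the pairs $(j,n)$ with $1\le j\le5$ and $106\le n\le a$. Thus
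$$J=5a+b-630.$$
The polynomial
$$\Lambda=w(w-\rho)\prod_{l=1}^J(u-l\sigma)(u-l\sigma-\rho)$$
vanishes on a ladder in the $(u,w)$-plane. The ladder contains the boundaries of the squares $[l\sigma,l\sigma+\rho]\times[0,\rho]$.

Choose rational homogeneous polynomials $\chi_1,\dots,\chi_J$ of a common degree $D_0$, all divisible by $P_3^2$, as follows. At the point $(k,0,0,1,0)$, $1\le k\le J$, the polynomial $\chi_k-\sigma^{D_0}$ and all $\chi_l$ with $l\ne k$ vanish to order at least $2a$. Such polynomials exist by interpolation in the chart $\sigma=1$, because $P_3$ is nonzero at these points.

Let $A(t,\rho)=\int_0^tr^{26}(\rho-r)^{26}\,dr$, so that $A(\rho,\rho)=A_0\rho^{53}$ with $A_0>0$. Put $D=D_0+b$ and
$$\omega=\sum_{l=1}^J\sigma^{D+1-D_0-n_l}\rho^{n_l-106}\,\chi_l\,A(u-l\sigma,\rho)\,w^{26}(\rho-w)^{26}\,e_{j_l}\ \in H_D(Y)^6.$$

Let $K_l(\sigma,\rho)$ be the integral of $\omega\,dw$ counterclockwise around the $l$-th square in the plane $s=0$. It is a polynomial, which we regard as a function on $Y$. For $\sigma$ near 1 and small $\rho$,
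$$K_l=A_0^2\,\sigma^{D+1}(\rho/\sigma)^{n_l}e_{j_l}+O(\rho^{2a+1}).\tag{4.1}$$
In particular, $K_l$ is divisible by $\rho^{106}$. So if $K=\sum k_lK_l$ with $k_l=O(1/\tau)$, then $\nabla K=O(\tau)$ where $\rho=O(\tau)$.

### 4.2. The group $G_0$

Let $V\subset\mathcal P_D(Y)^6$ be the span of the $\mathbb R^3$-translates of $(PH_{D-5})^6$. Equivalently, it is the span of their $\mathbb R^3$-derivatives of all orders.

We will use the following fact.

> (∗) If $R_0\in H_k$ and $\partial_e^kR_0\neq0$, then $h\mapsto\partial_e^k(R_0h)$ is a bijection of each $H_j$.

Indeed, a nonzero multiple of $R_0$ has degree at least $k$ along $e$, so the map is injective.

Applying (∗) to $\partial_s(sh)$ and to $\partial_u^4(P_3h)$ gives
$$(P_3H_{D-5})^6\subset V,\qquad\mathcal P_{D-5}(Y)^6\subset V.\tag{4.2}$$
Since $P_3^2$ divides $\omega$, the first $\mathbb R^3$-derivatives of $\omega$ lie in $V$. Hence $\omega(\cdot+x)-\omega\in V$ for all $x\in\mathbb R^3$.

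Let $T'$ have coordinates
$$x=(x_u,x_w,x_s)\in\mathbb R^3,\qquad(r_2,r_3,r_4)\in\mathbb R^3,\qquad c\in\mathbb R^5,\qquad q\in\mathbb R.$$
Let $T=\mathbb R^{15}\times T'$ act on polynomials on $Y$ by translation by $x$, as in (3.1). Then
$$G_0=\{(z,f)\in T\times\mathcal P_D(Y)^6:\ f-x_w\omega\in V\}$$
is a rational metabelian Carnot group. Its first layer consists of the vectors
$$\langle z,\varphi\rangle:=(z,\,x_w\omega+\varphi),\qquad z\in T,\quad\varphi\in(PH_{D-5})^6.$$
A path with velocity $\langle\dot z,\varphi_t\rangle$ ends with $f=f^\omega+f^\varphi$, where
$$f^\omega=\int\omega(\cdot+x(t))\,dx_w(t),\qquad f^\varphi=\int\varphi_t(\cdot+x(t))\,dt.\tag{4.3}$$

Define a linear map $o:T'\to Y$ by
$$\ell_1(o)=0,\qquad\ell_v(o)=-r_v\quad(v=2,3,4),\qquad\ell_5(o)=-\ell_5(x).\tag{4.4}$$
The linear form $\sigma$ of Section 3 is the $\sigma$-coordinate of $o$.

### 4.3. Stations

For $o\in Y$, put
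$$F_v(o)=(o+\mathbb R^3)\cap\{\ell_v=0\}\quad(v\ne3),\qquad F_3(o)=(o+\mathbb R^3)\cap\{s=w=0\}.$$
We call $F_3(o)$ the *rail*. Put $o^0=(0,0,0,1,0)$ and $F_v=F_v(o^0)$.

Let $d_3=(1,0,0)$, and let $d_1,d_2,d_4,d_5$ be $(-k,1,1)$ with $k=0,1,2,3$ respectively. Then $d_v$ is parallel to $F_v$, and $\ell_{v'}(d_v)\ne0$ for $v'\ne v$.

For a linear functional $Q$ on $\mathcal P_D(Y)$, write $Q[\varphi](y)=Q(\varphi(y+\cdot))$.

**Lemma 4.1.** Suppose that $Q[Ph](y)=0$ whenever $y\in\bigcup F_v$, $h\in H_{D-5}$ and $h(y)=0$. Then there are $k\in\mathbb R$ and $e\in Y$ such that
$$Q[Ph]=(k+\partial_e)(Ph)\quad\text{on }o^0+\mathbb R^3,\quad\text{for all }h\in H_{D-5}.$$
If $Q[Ph]$ vanishes on $\bigcup F_v$ for all $h\in H_{D-5}$, then $e=0$.

*Proof.* *Step 1: splitting $Q$.* For $h\in H_{D-6}$, the function $Q[\ell_v^2P_vh]$ vanishes on $F_v$. Differentiate four or more times along $d_v$ and use (∗). This gives $Q[\ell_v^2h]=0$ on $F_v$ for all $h\in\mathcal P_{D-6}$. Since $\ell_v(y+\cdot)=\ell_v$ for $y\in F_v$, the functional $Q$ annihilates $\ell_v^2\mathcal P_{D-6}$.

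Every monomial of degree at least 6 in $\ell_1,\dots,\ell_5$ is divisible by some $\ell_v^2$. Hence $Q=Q_0+Q_1$, where $Q_0$ depends only on terms of degree at most 5, and $Q_1$ only on terms of degree at least $D-3$. For $\varphi\in H_D$, the polynomial $Q_1[\varphi]$ has degree at most 3.

*Step 2: $Q_0$ has order at most 1.* Suppose instead that the largest $j$ with $Q_0|_{H_j}\ne0$ satisfies $2\le j\le5$. Fix a line in $F_v$ with direction $d_v$. A generic $\ell\in Y^*$ vanishes at a point $y$ of this line with $P_v(y)\ne0$.

Choose four other points on the line. Choose $\chi\in H_{D-4-j}$ vanishing to order 6 at each of them, with $\chi(y)\ne0$; this is possible since $D\ge33$. Put $h=\chi\ell^{j-1}$.

Both $Q[Ph]$ and $Q_0[Ph]$ vanish at the four points. So $Q_1[Ph]$, which has degree at most 3, vanishes on the whole line. Consequently
$$0=Q[Ph](y)=Q_0[Ph](y)=P_v(y)\chi(y)\,Q_0(\ell_v\ell^{j-1}).$$
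The powers $\ell^{j-1}$ of generic linear forms span $H_{j-1}$. Thus $Q_0$ annihilates $\sum_v\ell_vH_{j-1}=H_j$, a contradiction. So $Q_0[\varphi]=(k+\partial_e)\varphi$ for some $k,e$.

*Step 3: $Q_1$ contributes nothing.* By Step 2, $Q_0$ satisfies the hypothesis of the lemma, and hence so does $Q_1$. Therefore $Q_1[Ph](y)=\nu(y)h(y)$ on $F_v$, with $\nu$ independent of $h$.

Taking $h=\sigma^{D-5}$ shows that $\nu$ is a polynomial on $F_v$. Now take $h=\ell^{D-5}$, with $\ell$ nonconstant on $F_v$. Since $Q_1[Ph]$ has degree at most 3, we get $\nu=0$. So $Q_1[Ph]$ vanishes on the four distinct planes $F_1,F_2,F_4,F_5$. Having degree at most 3, it vanishes on all of $o^0+\mathbb R^3$.

For the last assertion, $\partial_eP$ must vanish on each $F_v$. This gives $\ell_v(e)=0$ for all $v$. ∎

A *station* is a triple $(v,y,\psi)$, where $y\in F_v$ is rational and $\psi=(\psi_0,\dots,\psi_5):Y\to\mathbb R^6$ is a rational linear map with $\psi_0(y)=0$ and $\psi_0(d_v)\ne0$. Its *lamps* are the polynomials $P\psi h$, where $h$ is a monomial of degree $D-6$.

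For $(o,c)$ near $(o^0,0)$, choose a *position* $y(o,c)\in F_v(o)$, continuous in $(o,c)$, such that
$$y(o^0,0)=y,\qquad(1,c)\cdot\psi(y(o,c))=0.$$
This is possible because $\psi_0(d_v)\ne0$. Put
$$V(o,c)=\{f\in V:\ f(o)=0,\ (1,c)\cdot\nabla f(o)=0\}.$$
Here and below, $\nabla f$ is the $6\times5$ Jacobian matrix.

**Lemma 4.2.** There is a finite set of stations with the following property. For $(o,c)$ near $(o^0,0)$, every $f\in V(o,c)$ is a linear combination, with coefficients $O(|f|)$, of their translated lamps $\varphi(\cdot+y(o,c)-o)$.

*Proof.* Both $P$ and $(1,c)\cdot\psi$ vanish at $y(o,c)$, so the translated lamps lie in $V(o,c)$.

For fixed $v$ and rational $y\in F_v$, the lamps of all stations $(v,y,\psi)$ span $\{Ph:h\in H_{D-5}^6,\ h_0(y)=0\}$. Rational points are dense in $F_v$. So Lemma 4.1 applies to each component of a functional on $V$ that annihilates all translated lamps at $(o^0,0)$. It shows that the functional is a combination of the entries of $f(o^0)$ and $\nabla f_0(o^0)$.

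Hence the translated lamps span $V(o^0,0)$, and finitely many stations suffice. By (4.2), $V(o,c)$ has codimension 11 for all $(o,c)$. The claim follows by continuity. ∎

Fix such a finite set of stations.

### 4.4. The program

Let $R$ be a large integer, to be fixed in Section 6. Every $\Sigma_i$ contains $\langle\mathbf 1_i,0\rangle$, and for odd $i$ it contains nothing else.

For even $i$, it also contains the vectors $\langle\mathbf 1_i\pm Rn,0\rangle$, where $n$ runs through a rational basis of the following subspace of $T'$.

- In phases 2 and 14, only $c$ and $q$ move.
- In phase $2v+2$, for $1\le v\le5$, the variable $q$ moves freely and $x$ moves within $\ker\ell_v$. At the same time $\dot r_{v'}=\ell_{v'}(\dot x)$ for $v<v'\le4$. All other coordinates are fixed.

Finally, $\Sigma_{2v+2}$ contains $\langle\mathbf 1_{2v+2},\pm R\varphi\rangle$ for each lamp $\varphi$ of each station $(v,y,\psi)$.

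To define the penalties, put $y=(u,w,s,\sigma,\rho)=o(\bar z')+x$, where $x$ belongs to the current state and $\bar z'$ is the final state.

- A lamp vector has penalty $\big((\sigma,c)\cdot\psi(y)\big)^2$.
- Every vector of phase 8 has the additional penalty $\Lambda(y)^2+(q^2+w^2-4\rho^2)^2$.

There are no other penalties. We multiply each squared term by an even power of $\sigma$, so that all terms have the same degree $E$.

### 4.5. The target region

Let $g^0=(z^0,f^0)$ be given by
$$\theta_i=\tfrac1{30},\quad x=0,\quad c=0,\quad q=0,\quad r_v=-\ell_v(o^0),\quad f^0=(0,u,w,s,\sigma-1,\rho).$$
At this point $o=o^0$. Write $f=(f_0,f_*)$, where $f_*$ has five components. Then $\nabla f^0_0=0$ and $\nabla f^0_*$ is the identity matrix.

Fix a sufficiently small compact neighbourhood $\mathcal N$ of $g^0$, independent of $R$, and let $\mathcal Z=z(\mathcal N)$. With $o=o(z')$, put
$$\mathcal N_\tau=\{(z,f)\in\mathcal N:\ \tau\le\rho(o)\le2\tau,\ |f(o)|\le\tau^{106}\}.$$
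The map $(z,f)\mapsto(\rho(o),f(o))\in\mathbb R^7$ is a submersion vanishing at $g^0$. Hence
$$|\mathcal N_\tau|\gtrsim\tau^{637}.\tag{4.5}$$

## 5. Cheap runs have few endpoints

**Proposition 5.1.** For each fixed $C_1$, the endpoints in $\mathcal N_\tau$ of runs of cost at most $C_1\delta$ lie in a set of measure $O(\tau^{638})$.

*Proof.* Consider such a run, with endpoint $(\bar z,f)$. Put $o=o(\bar z')$ and $y(t)=o+x(t)$. The curve $z(t)$ has bounded length.

*Step 1: the phases occur in order.* Each $\mu_i$ has total mass $\gtrsim1$. For odd $i$, let $t_i$ be a median of $\mu_i$. Since $\operatorname{Inv}\lesssim\delta$,
$$\mu_j([0,t_i])\lesssim\delta\quad(j>i),\qquad\mu_j([t_i,1])\lesssim\delta\quad(j<i).$$
So the $t_i$ increase. For even $i$, the measure $\mu_i$ has mass $O(\delta)$ outside $I_i=[t_{i-1},t_{i+1}]$.

For $v=2,3,4$, the quantity $\ell_v(x)-r_v$ is preserved by all phases up to $2v+2$, while $r_v$ is preserved by all phases from $2v+2$ on. Also $\ell_1(x)$ is preserved up to phase 4, and $\ell_5(x)$ from phase 12 on. By (4.4),
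$$\ell_v(y(t))=O(\delta)\quad\text{on }I_{2v+2}.$$
The same bound holds for $\ell_1$ before $I_4$, and for $\ell_5$ after $I_{12}$. Thus
$$P(y(t))=O(\delta)\ \text{ for all }t,\qquad P_3(y(t))=O(\delta)\ \text{ for }t\notin I_8.\tag{5.1}$$
Moreover, $c(t)=c+O(\delta)$ on $I_4\cup\dots\cup I_{12}$, for a bounded constant vector $c$. Put $\hat c=(\sigma,c)$.

*Step 2: the lamps.* We claim that
$$f^\varphi(o)=O(\delta),\qquad\hat c\cdot f^\varphi(o)=O(\delta^{3/2}),\qquad\hat c\cdot\nabla f^\varphi(o)=O(\delta^{1/2}).\tag{5.2}$$
The first bound follows from (4.3) and (5.1).

The error term, and the lamps used outside their own interval, have total weight $O(\delta)$. By (5.1), they contribute $O(\delta^2)$ to the value and $O(\delta)$ to the gradient. Any other lamp $\varphi=P\psi h$ satisfies
$$|\hat c\cdot\varphi(y)|\lesssim\delta\,|\hat c\cdot\psi(y)|,\qquad|\hat c\cdot\nabla\varphi(y)|\lesssim\delta+|\hat c\cdot\psi(y)|.$$
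The penalty and the Cauchy–Schwarz inequality give $\int_{I_{2v+2}}\lambda_X|\hat c\cdot\psi(y)|\,dt\lesssim\delta^{1/2}$ for its vectors $X$. This proves (5.2).

*Step 3: the run stays near the ladder.* Let $\Theta=(\Lambda(y),\,q^2+w^2-4\rho^2)$, so that $\int|\Theta|^2d\mu_8\lesssim\delta$. Each time in $I_8$ lies in a subinterval of $I_8$ of $\mu_8$-mass $\delta^{1/3}$. On that subinterval $\Theta$ varies by $O(\delta^{1/3})$. Hence $\Theta=O(\delta^{1/3})$ throughout $I_8$.

It follows that $w=O(\tau)$ on $I_8$. At most four factors of $\Lambda$ can be smaller than $\frac1{10}$ in absolute value at one time, so one factor is $O(\delta^{1/12})$. Put $\eta=\delta^{1/13}$, which is much smaller than $\tau$, and let
$$\mathcal O=\{t\in I_8:\operatorname{dist}(w(t),\{0,\rho\})>\eta\}.$$
On each component of $\mathcal O$, the coordinate $u$ stays within $\eta$ of a single rung, $u=l\sigma$ or $u=l\sigma+\rho$.

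The endpoints of $I_8$ are not in $\mathcal O$. Indeed, there $\ell_2(y)$ or $\ell_4(y)$ is $O(\delta)$, so $u$ is near $0$ or $-\sigma$.

Consequently, at the two ends of a component of $\mathcal O$, the coordinate $w$ either has the same value or takes the values $\eta$ and $\rho-\eta$. Call components of the second kind *crossings*. There are $O(1/\tau)$ of them. Let $k_l$ be the number of upward minus downward crossings at the rung $l\sigma+\rho$, and put $K=\sum k_lK_l$.

*Step 4: the integral of $\omega$ is quantized.* Let $\xi\in Y$ with $|\xi-o|\le\eta$, and use primes for the coordinates of $\xi+x(t)$. Note that $\eta^{26}=\delta^2=\tau^{2a}$.

On $I_8\setminus\mathcal O$, the factor $w'^{26}(\rho'-w')^{26}$ gives $\omega(\xi+x)=O(\delta^2)$.

On a component of $\mathcal O$ at either rung of the $l$-th square, $\xi+x$ is within $O(\tau)$ of $\sigma'(l,0,0,1,0)$. So $\chi_l=\sigma'^{D_0}+O(\delta^2)$ there, and the other $\chi_k$ are $O(\delta^2)$. At the left rung this gives $\omega(\xi+x)=O(\delta^2)$. At the right rung it gives
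$$\omega(\xi+x)=A_0\,\sigma'^{D+1-n_l}\rho'^{\,n_l-53}\,w'^{26}(\rho'-w')^{26}\,e_{j_l}+O(\delta^2).$$

The integral of $w'^{26}(\rho'-w')^{26}\,dw'$ is $\pm A_0\rho'^{53}+O(\eta^{27})$ over a crossing, and zero over any other component. By (4.1),
$$\int_{I_8}\omega(\xi+x)\,dx_w-K(\xi)=O(\delta^2)\qquad\text{for }|\xi-o|\le\eta.$$
The left side is a polynomial in $\xi$ of bounded degree, so its gradient at $o$ is $O(\delta^2/\eta)$.

Outside $I_8$, we have $\omega(y)=O(\delta^2)$ and $\nabla\omega(y)=O(\delta)$, by (5.1) and because $P_3^2$ divides $\omega$. Therefore
$$(f^\omega-K)(o)=O(\delta^2),\qquad\nabla(f^\omega-K)(o)=O(\delta).\tag{5.3}$$

*Step 5: counting.* Put $\Phi=(f-K)(o)$ and $M=\nabla(f-K)(o)$. Split off their zeroth rows: $\Phi=(\Phi_0,\Phi_*)$ and $M=(M_0,M_*)$. The $5\times5$ matrix $M_*$ is close to the identity. By (5.2) and (5.3),
$$\Phi=O(\delta),\qquad\sigma\Phi_0+c\,\Phi_*=O(\delta^{3/2}),\qquad\sigma M_0+c\,M_*=O(\delta^{1/2}).$$
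Eliminating $c$ gives
$$\Phi_*=O(\delta),\qquad\Phi_0=M_0M_*^{-1}\Phi_*+O(\delta^{3/2}).\tag{5.4}$$

Fix $\bar z$ and the integers $k_l$. By (4.2), $V$ contains all affine polynomials. So $(\Phi,M)$ can be completed to affine coordinates for $f$ whose Jacobian is independent of $\bar z$ and $k$. Thus (5.4) confines $f$ to a set of measure $O(\delta^{5}\delta^{3/2})$.

There are $O(\tau^{-J})$ choices of $(k_l)$, and $\bar z$ ranges over a set of measure $O(\tau)$. The total measure is at most a constant times
$$\tau^{1-J}\delta^{13/2}=\tau^{631+\frac32a-b}=\tau^{638}.\qquad∎$$

## 6. Endpoints of cheap runs are dense in one central direction

**Proposition 6.1.** If $R$ is large enough, the following holds for small $\tau$. For every $(\bar z,f)\in\mathcal N_\tau$ there is a real number $t_0=O(\varepsilon)$ such that $(\bar z,f+t_0e_0)$ is the endpoint of a neat run of cost $O(\delta)$. The curve $x(t)$ of this run monotonically traverses a unit segment parallel to the $u$-axis.

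*Proof.* Put $o=o(\bar z')$. The constants in Steps 1–4 do not depend on $R$.

*Step 1: winding numbers.* We find integers $k_l=O(1/\tau)$, a point $o'=o+O(\delta)$ and a number $t_0=O(\varepsilon)$ such that $K=\sum k_lK_l$ satisfies
$$f(o')+t_0e_0=K(o').\tag{6.1}$$

Since $f(o)=O(\tau^{106})$, formula (4.1) lets us expand $f_*(o)$ greedily in powers of $\rho/\sigma$. This gives integers $k_l=O(1/\tau)$, for the indices with $j_l\ge1$, such that $(f_*-K_*)(o)=O(\delta)$. For now set the other $k_l$ equal to zero.

On the ball of radius $\tau$ about $o$, the Jacobian of $f_*-K_*$ is close to the identity. So this map has a zero $o''=o+O(\delta)$.

We have $f_0(o'')=O(\tau^{106})$. A second greedy expansion gives the integers $k_l$ with $j_l=0$, such that $(f_0-K_0)(o'')=O(\varepsilon)$. By (4.1), this changes $K_*$ by only $O(\delta^2)$. So the new map $f_*-K_*$ has a zero $o'=o''+O(\delta^2)$. Since $\delta^2\le\varepsilon$, (6.1) holds with $t_0=(K_0-f_0)(o')=O(\varepsilon)$.

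*Step 2: the itinerary.* Let $c'\in\mathbb R^5$ be small; it is chosen in Step 3. We describe the motion of $y'=o'+x$, starting at $o'$. Stations are placed at their positions $y(o',c')$, and the squares are those with parameters $\sigma(o'),\rho(o')$.

1. Move by $O(\delta)$ in the $u$-direction to reach $F_1(o')$.
2. Within $F_1(o')$, visit its stations and go to $F_2(o')$.
3. Within $F_2(o')$, visit its stations and go to the rail.
4. Along the rail, visit its stations and wind $k_l$ times around the $l$-th square, for each $l$. Then follow the rail to $F_4(o')$.
5. Within $F_4(o')$, visit its stations and go to $F_5(o')$.
6. Within $F_5(o')$, visit its stations and go to the point that differs from $o'+\bar x$ only in the $u$-coordinate.
7. Move in the $u$-direction to $o'+\bar x$. By (4.4), this move has length $O(\delta)$.

The total length is bounded, because the squares have side $O(\tau)$. The last part of item 4 contains a unit segment parallel to the $u$-axis.

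*Step 3: choosing $c'$.* The polynomial $\omega$ vanishes to second order on $F_v(o')$ for $v\ne3$. Also $dx_w=0$ on the rail and in items 1 and 7. So only the squares contribute to the value and gradient of $f^\omega$ at $o'$. Hence $f^\omega(o')=K(o')$, and $\nabla f^\omega(o')$ is $O(\tau)$ and independent of $c'$.

The polynomial $\tilde f=f+t_0e_0-f^\omega$ lies in $V$ and is bounded. By (6.1), it vanishes at $o'$. Its Jacobian at $o'$ is independent of $c'$ and close to $\nabla f^0$. So there is a unique small $c'$ with $(1,c')\cdot\nabla\tilde f(o')=0$. For this choice, $\tilde f\in V(o',c')$.

By Lemma 4.2, we can use the lamps at the stations, in bounded amounts, so that $f^\varphi=\tilde f$. The final polynomial is then $f+t_0e_0$.

*Step 4: realizing the itinerary as a run.* Perform the phases in order, spending time $\theta_i(\bar z)$ in phase $i$.

- In phase 2, set $c=\sigma(o)c'$ and $q=2\rho(o')$.
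- Perform items 2–6 in phases 4, 6, 8, 10 and 12. During phase 8, keep $q=(4\rho(o')^2-w(y')^2)^{1/2}$. This has bounded variation, since $0\le w(y')\le\rho(o')$.
- In phase 14, move $c$ and $q$ to their values in $\bar z$.

All lengths and lamp amounts are bounded independently of $R$. So they fit into the allotted times once $R$ is large. Fix such an $R$.

Perform item 1 just after phase 1, and item 7 just before phase 15, using the error term. After phase 14 we have $r_v=-\ell_v(o')+O(\delta)=\bar r_v+O(\delta)$. Correct this with the error term as well. Spend the unused time at rest before phase 15. The result is a neat run ending at $(\bar z,f+t_0e_0)$.

*Step 5: the cost.* We have $\operatorname{Inv}=0$ and $\int|\operatorname{err}|=O(\delta)$. The penalties are evaluated at $o+x=y'+O(\delta)$. Each expression squared in a penalty is therefore $O(\delta)$ whenever that penalty applies. So $\operatorname{Pen}=O(\delta^2)$. ∎

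## 7. Proof of Proposition 2.1

Apply Proposition 3.1 to the program of Section 4. This gives a rational metabelian Carnot group $G=G_0\times U$ and a set $\mathcal X$. Haar measure is Lebesgue measure in the coordinates $(z,f,p)$.

Let $Z$ be the constant polynomial $e_0\in V$, which is central. Let $W=P_3u^{D-5}e_0$. By (4.2), $W\in V$. It is homogeneous of degree $D-1$, so $W\in\mathfrak g_2$.

Let $(z,f)\in\mathcal N_\tau$. Propositions 6.1 and 3.1(b) give $t_0=O(\varepsilon)$ and a set of $p\in U$, of measure $\gtrsim\delta$, such that
$$(z,f+t_0e_0,p)\in\mathcal B,\qquad\Psi(z,p)\ge1-C_2\delta .$$
In particular, $(z,f,p)\in\mathcal B\exp([-C\varepsilon,C\varepsilon]Z)$.

We next show that $(z,f,p)\in\mathcal B_{C\varepsilon}$. The path to $(z,f+t_0e_0,p)$ has bounded speed, and its $x$-curve traverses a segment $x_0+[0,1]d_3$. Since $\partial_u^{D-1}W=(D-1)!\,e_0$, the polynomial $t\mapsto W(\cdot+x_0+td_3)$ has degree $D-1$ and leading coefficient $e_0$.

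Let $L(t)$ be a polynomial that is orthogonal on $[0,1]$ to all polynomials of degree less than $D-1$, normalized by $\int_0^1L(t)t^{D-1}dt=1$. Then
$$\int_0^1L(t)\,W(\cdot+x_0+td_3)\,dt=e_0.$$
So adding suitable $O(\varepsilon)$ multiples of $W$ to the velocity along this segment changes the final value of $f$ by exactly $-t_0e_0$. It does not change $z$ or $p$. Hence $(z,f,p)\in\mathcal B_{C\varepsilon}$.

If $(z,f,p)$ belonged to $\mathcal B$, then by Proposition 3.1(a), $(z,f)$ would be the endpoint of a run of cost at most $C_1\delta$, for a fixed $C_1$. By Proposition 5.1 and (4.5), this is impossible for all $(z,f)$ in a subset of $\mathcal N_\tau$ of measure $\gtrsim\tau^{637}$. Fubini's theorem now gives
$$\big|\big(\mathcal B_{C\varepsilon}\cap\mathcal B\exp([-C\varepsilon,C\varepsilon]Z)\big)\setminus\mathcal B\big|\gtrsim\delta\,\tau^{637}=\varepsilon^{(a+637)/(\frac32a-7)}.$$

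This holds for all small $\tau$, and hence for all small $\varepsilon$. The exponent tends to $2/3$ as $a\to\infty$. Choosing $a$ so that it is less than $\gamma$ absorbs the constants. This proves Proposition 2.1, and with it Theorems 1 and 2. ∎

**Remark.** Every doubling length space has the annular decay property with some positive exponent [5]. Theorem 1 shows that the exponent 1 for nilpotent groups cannot be obtained from the conjectured asymptotics for balls. If it holds in general, it needs a different proof.
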